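\documentclass[reqno,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Ex{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cA{\mathcal{A}}
\def\p{\mathsf{p}}
\def\q{\mathsf{q}}
\def\sB{\mathsf{b}}
\def\sD{\mathsf{D}}
\def\fd{\mathfrak{d}}
\def\sd{\mathbin{\triangle}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\supp{\operatorname{supp}}

\begin{document}

\title[Topological changes in the Stefan problem]
{On the finiteness of topological changes in the two-phase Stefan problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
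In dimensions $n\le7$, the two-phase Stefan problem with surface tension on a flat torus has, for data of any size, a global weak solution whose interface is uniformly $C^{1,\alpha}$ at every time and changes its topology only finitely often. In the plane we prove this, away from the initial time, for every weak solution in the sense of Luckhaus. We also show that these solutions satisfy the energy identity and that their interfaces have one-sided limits at every time. The main tool is a monotonicity formula for the memory that the interface leaves in the enthalpy.
\end{abstract}
\maketitle

\section{\bf Introduction}

This article is concerned with what happens to the interface in the two-phase Stefan problem with surface tension after the classical solution has ceased to exist. We show that in dimensions $n\le7$ the evolution can always be continued forever, so that the interface is an embedded $C^{1,\alpha}$-hypersurface at every instant and changes its topology only finitely many times. In the plane we prove that this does not depend on a special construction: it is a regularity property of all weak solutions in the sense of Luckhaus.

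Our method is to eliminate the temperature. The phase then maximizes, at each time, a functional that remembers the earlier interfaces. An earlier interface of age $r$ at distance $z$ enters with the weight $G(z,r)$, where $G$ is the one-dimensional heat kernel. The decisive fact is that $G(0,r)-G(z,r)$ decreases in $r$ for every $z$. As a result, the value of a piece of the actual interface increases, however irregularly it moves, while the value of an unoccupied position decreases. This keeps the solution from switching back and forth. The monotone quantity is a nonlinear relative of the Graffi--Volterra free energy in viscoelasticity, see \cite{FM}.

Let $\T$ be a flat torus of dimension $n\ge2$. One phase occupies the set $E(t)\subset\T$, with interface $\Gamma(t)=\partial E(t)$, outer normal $\nu$, normal velocity $V$ and mean curvature $H=\dv_\Gamma\nu$. The relative temperature is $u$. We take the same conductivity in both phases. After scaling, the \emph{Stefan problem with surface tension} reads
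\begin{equation}\label{stefan}
\left\{\begin{aligned}
\partial_tu-\Delta u&=0&&\text{in}&&\T\setminus\Gamma(t),\\
V&=[\![\partial_\nu u]\!]&&\text{on}&&\Gamma(t),\\
u&=H&&\text{on}&&\Gamma(t),\\
u(0)=u_0,\quad E(0)&=E_0.
\end{aligned}\right.
\end{equation}

Classical solutions are well understood for as long as they exist. J.~Escher, J.~Pr\"uss and G.~Simonett \cite{EPS} constructed analytic solutions for graphs. J.~Pr\"uss, Y.~Shao and G.~Simonett \cite{PSS} proved that closed interfaces are analytic in space and time on the maximal interval of existence, in a thermodynamically consistent model of which \eqref{stefan} is the first order approximation. Global results require either data close to an equilibrium, as in M.~Had\v zi\'c and Y.~Guo \cite{HG}, or a priori assumptions such as a uniform ball condition, as in J.~Pr\"uss, G.~Simonett and R.~Zacher \cite{PSZ}. Some restriction is necessary: A.M.~Me\u{\i}rmanov \cite{Mei} showed that classical solutions break down even for balls.

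Global weak solutions with a sharp interface are due to S.~Luckhaus \cite{Luc}. Other constructions were given by F.~Almgren and L.~Wang \cite{AW}, M.~R\"oger \cite{Roe}, and R.~Rossi and G.~Savar\'e \cite{RS}; see also A.~Visintin \cite{Vis}. These solutions may jump, and their interface is defined only for almost every time. Since the energy does not obey the chain rule, the gradient flow theory gives only an energy inequality, see \cite{RSS}. N.~Guillen \cite{Gui} proved $C^{2,\alpha}$-regularity in space under the assumption that the interface is Lipschitz in space and time. For radial data, S.~Nadtochiy and M.~Shkolnikov \cite{NS} constructed solutions whose radius has one-sided limits; uniqueness in that class and an equation for the jumps are studied in \cite{GNS1,GNS2}. Without symmetry or smallness, we know of no result that excludes infinitely many topological changes in finite time, or that provides one-sided limits.

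Write $\chi(t)$ for the characteristic function of $E(t)$, $P$ for the perimeter, and $e=u+\chi$ for the enthalpy. A measurable pair $(u,E)$ is a \emph{weak solution} of \eqref{stefan} if
\begin{itemize}
\item[(W1)] $u\in L_\infty(\R_+;L_2)$, $\nabla u\in L_2(\R_+;L_2)$, $P(E(\cdot))\in L_\infty(\R_+)$, and $\partial_te=\Delta u$ in the sense of distributions, with $e(0)=u_0+\chi_{E_0}$;
\item[(W2)] for a.e.\ $t$ and all smooth vector fields $X$,
$$\int_{\partial^*E(t)}\dv_\Gamma X=\int_{E(t)}\dv(u(t)X).$$
\end{itemize}
It is a \emph{Luckhaus solution} if it also has the minimality property produced by the scheme of \cite{Luc}:
\begin{itemize}
\item[(L)] for a.e.\ $t$, the set $E(t)$ minimizes $F\mapsto P(F)+\frac12\int_\T(e(t)-\chi_F)^2$.
\end{itemize}
The energy is $\cE(t)=\frac12\int_\T u(t)^2+P(E(t))$. No energy inequality is part of these definitions. Our results are as follows.

\begin{theorem}\label{thm1}
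{\rm($2\le n\le7$).}
Let $n<p<\infty$, $u_0\in L_p(\T)$ and $P(E_0)<\infty$. Then \eqref{stefan} has a global weak solution with the following properties.
\begin{itemize}
\item[(a)] For every $t>0$, $\Gamma(t)$ is a compact embedded hypersurface, possibly empty, of class $C^{1,\alpha}$ with $\alpha=\frac12(1-\frac np)$. The bounds do not depend on $t$.
\item[(b)] $\cE(t)+\int_s^t\int_\T|\nabla u|^2\le\cE(s)$ for $s=0$ and a.e.\ $s>0$, and a.e.\ $t>s$.
\item[(c)] There are finitely many times $0=T_0<\dots<T_N<T_{N+1}=\infty$ such that, for each $i$, all the sets $E(t)$ with $T_i<t<T_{i+1}$ are ambient isotopic.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
{\rm($n=2$).}
Let $(u,E)$ be any Luckhaus solution. After a change on a null set of times, the following holds for every $t_0>0$.
\begin{itemize}
\item[(a)] For every $t\ge t_0$, $\Gamma(t)$ is a finite union of disjoint embedded closed curves of class $C^{1,9/10}$. The bounds do not depend on $t$.
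\item[(b)] $\cE$ is H\"older continuous with exponent $1/2$ on $[t_0,\infty)$, and
$$\cE(t)+\int_s^t\int_\T|\nabla u|^2=\cE(s)\qquad\text{for all }t_0\le s<t.$$
\item[(c)] The map $t\mapsto\Gamma(t)$ is right continuous and has left limits in the $C^1$-topology. For each $\varepsilon>0$, only finitely many of its jumps in $[t_0,\infty)$ exceed $\varepsilon$ in Hausdorff distance.
\item[(d)] The isotopy class of $\Gamma(t)$ changes only finitely many times in $[t_0,\infty)$.
\end{itemize}
\end{theorem}

\begin{remark}
(a) Every classical solution of \eqref{stefan} on a finite maximal interval $[0,t_+)$ extends to a global weak solution with finitely many topological changes. Indeed, its perimeter is bounded by the initial energy, so $e(t_+)\in L_p$ by Lemma~\ref{Lp}. Theorem~\ref{thm1} then applies at time $t_+$, with any $L_1$-limit point of $E(t)$ as the initial set.
\smallskip\\
(b) Theorem~\ref{thm1} has a short proof, because there we may put a price on large jumps. The jumps of a Luckhaus solution cost no energy, and bounded dissipation only suggests $\sum\sqrt{\tau_i}<\infty$ for the time gaps $\tau_i$ between large jumps. This allows infinitely many of them. Most of the paper is therefore devoted to Theorem~\ref{thm2}.
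\smallskip\\
(c) Theorem~\ref{thm2} has to be stated for $\Gamma(t)$ and not for $E(t)$. If $e\equiv1/2$, any measurable switching between $E=\emptyset$ and $E=\T$ is a Luckhaus solution.
\smallskip\\
(d) We do not prove Theorem~\ref{thm2} for $n\ge3$. The obstacle is step (ii) in the proof of Proposition~\ref{mono}, where curves are cut at finitely many points. Nor do we claim uniqueness, or smoothness between the topological changes. Unequal conductivities and the nonlinear model of \cite{PSS,PSZ} are not covered.
\qed
\end{remark}

\textbf{Notations:}
We put $A=-\Delta$ and $S(r)=\exp(-rA)$. The norm and inner product of $L_2(\T)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The volume of $F$ is $|F|$, and $N_\varepsilon(K)$ is the closed $\varepsilon$-neighborhood of $K$. We set $\dist(\cdot,\emptyset)=\infty$, so that $\emptyset$ is isolated in the Hausdorff metric. We write $a\lesssim b$ for $a\le Cb$, and
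$$G(z,r)=(4\pi r)^{-1/2}\exp(-z^2/4r),\qquad [z]_r=\min\{z^2/r,1\}.$$
We use the standard estimate $\|(1-S(r))\chi_F\|_{L_1}\lesssim\sqrt r\,P(F)$ without comment.

\section{\bf Regularity of the interface at a fixed time}

\subsection{\bf Almost minimal boundaries}
This subsection combines linear theory with known results on almost minimal boundaries, which also appear in \cite{Gui}. Since $\partial_te+Ae=A\chi$, we have
\begin{equation}\label{duh}
e(t)=S(r)e(t-r)+\int_0^rAS(\rho)\chi(t-\rho)\,d\rho,\qquad0<r\le t.
\end{equation}

\begin{lem}\label{Lp}
For $1\le p<\infty$,
$$\|AS(r)\chi_F\|_{L_p}\lesssim P(F)^{1/p}\,r^{1/(2p)-1}\exp(-cr).$$
Hence $e(t)-S(t)e(0)$ is bounded in $L_p$ in terms of $p$ and $\operatorname{ess\,sup}P(E(\cdot))$.
\end{lem}
\begin{proof}
Interpolate between $\|AS(r)\chi_F\|_{L_1}\lesssim r^{-1/2}\exp(-cr)P(F)$ and $\|AS(r)\chi_F\|_{L_\infty}\lesssim r^{-1}\exp(-cr)$, and use \eqref{duh}.
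\end{proof}

Let $\cA(p,K)$ be the class of sets $F\subset\T$ such that
$$P(F)\le P(F')+K|F\sd F'|^{1-1/p}\qquad\text{for all }F'\subset\T.$$
The following is the regularity theorem of U.~Massari and I.~Tamanini \cite{Mas,Tam1,Tam2}. The uniformity of the constants follows from the small excess theorem there by compactness.

\begin{prop}\label{tam}
Let $n\le7$, $p>n$ and $\alpha=\frac12(1-\frac np)$. There are $r_0,C>0$ such that every $F\in\cA(p,K)$ is, in each ball of radius $r_0$ centered on $\partial F$, the subgraph of a function of $C^{1,\alpha}$-norm at most $C$. The class $\cA(p,K)$ is compact in $L_1$, and within it $L_1$-convergence implies $C^1$-convergence of the boundaries.
\end{prop}

For $n=2$ the exponent improves to $(p-2)/(p+1)$. Indeed, suppose that a short arc with chord of length $l$ has maximal distance $b$ from the chord. Replacing the arc by the chord gives $b^2/l\lesssim(lb)^{1-1/p}$, that is, $b\lesssim l^{1+(p-2)/(p+1)}$.

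\subsection{\bf Parameterization over a fixed curve}
From here to the end of Section~5.2, $n=2$ and $(u,E)$ is a Luckhaus solution. We fix an arbitrary $t_*\in(0,1)$ and consider times $t\ge2t_*$. Constants may depend on the solution and on $t_*$, but not on $t$. Put
$$J_t(F)=\int_F\big(e(t)-\tfrac12\big)-P(F),\qquad M(t)=\max_FJ_t(F).$$
Condition (L) says that $E(t)$ maximizes $J_t$, and then $\cE(t)=\frac12\|e(t)\|^2-M(t)$. We use this formula to define $\cE(t)$ for all $t$.

A time $t$ is \emph{good} if $u(t)\in H^1$, (W2) and (L) hold at $t$, and $t$ is a Lebesgue point of $\chi:\R_+\to L_1$. Almost every time is good. A set is \emph{regular} if it belongs to $\cA(30,K)$ with $K=3\sup_{t\ge t_*}\||e(t)|+1\|_{L_{30}}$, which is finite by Lemma~\ref{Lp}. Maximizers of $J_t$ are regular. Regular sets are uniformly $C^{1,\alpha}$, where from now on
$$\alpha=9/10.$$
If $F$ is regular, $\p\in\partial F$ and $\dist(\p,\partial F')\ge\varepsilon$ with $\varepsilon\le r_0$, then $|F\sd F'|\gtrsim\varepsilon^2$.

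By mollification, a regular set $F$ has a smooth reference curve $\Sigma$, in general disconnected, with uniform bounds. We use normal coordinates $(x,y)\in\Sigma\times(-2r_1,2r_1)$, with a fixed $r_1\le r_0/4$. In them $F=\{y<g(x)\}$, the area element is $j\,dx\,dy$ with $j$ affine in $y$, and we arrange that $|g|/r_1$, $|g'|$ and $|j-1|$ are at most $1/100$. The one-dimensional Sobolev inequality on the fibers gives
\begin{equation}\label{trace}
\|w\|_*:=\Big(\int_\Sigma\sup_{|y|<r_1}|w|^2\,dx\Big)^{1/2}\lesssim r^{-1/4}\|w\|+r^{1/4}\|\nabla w\|,\qquad0<r\le1.
\end{equation}

Let $t$ be good, $E=E(t)=\{y<g\}$ and $u=u(t)$. For a small Lipschitz function $d$ on $\Sigma$, let $E^d$ be the set obtained by replacing $g$ by $g+d$. The length $\int_\Sigma(j(x,g)^2+g'^2)^{1/2}dx$ is convex in $g$. So (W2) yields $P(E^d)\ge P(E)+\int_\Sigma(uj)(x,g)\,d\,dx$. Since $e-\frac12$ equals $u+\frac12$ in $E$ and $u-\frac12$ outside, we get for $|d|\le\lambda$
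\begin{equation}\label{corner}
J_t(E)-J_t(E^d)\ge\tfrac12|E^d\sd E|-\int_\Sigma|d|\,O_\lambda\,dx,
\end{equation}
where $O_\lambda(x):=\sup_{|y-g(x)|\le\lambda}|(uj)(x,y)-(uj)(x,g(x))|$.

\subsection{\bf The memory of the interface}
Let $\bar e$ be the mean of $e$, which is constant in time. Put $Z=-\nabla A^{-1}(e-\bar e)$ and $\mu_t=-\nabla\chi(t)$. Thus $\dv Z=e-\bar e$, and $\mu_t$ is $\nu$ times the length measure on $\Gamma(t)$. We have
\begin{gather}
J_t(F)=\int_{\partial^*F}(Z(t)\cdot\nu-1)+(\bar e-\tfrac12)|F|,\label{JZ}\\
Z(t)=S(r)Z(t-r)+\int_0^rS(\rho)\mu_{t-\rho}\,d\rho.\label{Zduh}
\end{gather}

\begin{lem}\label{flat}
Let $F$ be regular, $\mu=-\nabla\chi_F$, $\p\in\T$ and $0<r\le1$. Let $\q\in\partial F$ be a nearest point to $\p$, or, if $\p\in\{|y|<r_1\}$, the point on the fiber of $\p$. With $z=(\p-\q)\cdot\nu(\q)$,
\begin{align*}
AS(r)\chi_F(\p)&=\partial_zG(z,r)+O(r^{\alpha/2-1}),\\
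\partial_r^kS(r)\mu(\p)&=\nu(\q)\,\partial_r^kG(z,r)+O(r^{(\alpha-1)/2-k}),\qquad k=0,1.
\end{align*}
\end{lem}
\begin{proof}
Lift to $\R^2$. The formulas are exact for the tangent half-plane $\Pi$ of $F$ at $\q$. The set $F\sd\Pi$ misses a disc around $\p$ of radius comparable to $|\p-\q|$. Hence it meets the disc of radius $R$ around $\p$ in area $O(R^{2+\alpha})$, for every $R$. Therefore the $l$-th spatial derivatives of $S(r)(\chi_F-\chi_\Pi)$ at $\p$ are $O(r^{(\alpha-l)/2})$.
\end{proof}

In the same way, $|\nabla^lS(r)\mu|\lesssim r^{-(l+1)/2}$. So \eqref{Zduh} with $r=t_*$ shows that $Z$ is bounded and
\begin{equation}\label{Zreg}
|Z(t)-Z(s)|\lesssim|t-s|^{1/2},\qquad|Z(t,\p)-Z(t,\q)|\lesssim|\p-\q|\log\frac1{|\p-\q|}
\end{equation}
for $|\p-\q|\le1/2$. In particular $|J_t(F)-J_s(F)|\lesssim P(F)|t-s|^{1/2}$. Thus $M$ is H\"older continuous with exponent $1/2$, and limits of maximizers are maximizers.

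Since $\partial_rG(z,r)=\partial_rG(0,r)(1-2w)\exp(-w)$ with $w=z^2/4r$, we have
\begin{equation}\label{Gineq}
|\partial_rG(0,r)|-|\partial_rG(z,r)|\gtrsim r^{-3/2}[z]_r.
\end{equation}
This inequality is the source of the monotonicity formula. We also need that near-maximizers can only meet tangentially.

\begin{lem}\label{angle}
Let $F_1,F_2$ be regular with $J_t(F_i)\ge M(t)-\delta$. If $\q_i\in\partial F_i$ and $|\q_1-\q_2|\le\delta$, then $|\nu_{F_1}(\q_1)-\nu_{F_2}(\q_2)|\lesssim\delta^{\alpha/4}$.
\end{lem}
\begin{proof}
Let $\vartheta$ be the angle between the normals. In a disc around $\q_1$ of generic radius $l\in(\sqrt\delta,2\sqrt\delta)$, each $\partial F_i$ lies within $O(l^{1+\alpha})$ of a diameter. Up to sets of length $O(l^{1+\alpha})$, both $F_1\cap F_2$ and the complement of $F_1\cup F_2$ meet the boundary circle in an arc of opening $\pi-\vartheta$. Inside the disc, replace these two sets by the circular segments on those arcs. Call the modified intersection and union $F_3$ and $F_4$. By submodularity of the perimeter outside the disc,
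$$P(F_3)+P(F_4)\le P(F_1)+P(F_2)-4l+4l\cos(\vartheta/2)+Cl^{1+\alpha}.$$
The sum of the volume terms changes by $O(l^{29/15})$. Since $J_t(F_3)+J_t(F_4)\le2M(t)$, we obtain $l\vartheta^2\lesssim\delta+l^{1+\alpha}$.
\end{proof}

\section{\bf The energy identity}

We prove the energy identity by showing that the flux of energy to small scales vanishes along a sequence of scales, in the spirit of \cite{CET}. A hole-filling argument, as in \cite{Wid}, then gives a rate.

Let $\psi(x)=x^{1/4}/(1+x^{1/4})$. Then $x\psi'(x)$ is comparable to $\min\{x^{1/4},x^{-1/4}\}$. For small $h>0$ put $L=\log(1/h)$ and
$$D=\|\nabla u\|^2,\qquad D_h=\langle Au,\psi(hA)u\rangle,\qquad b_h=h\,\partial_hD_h.$$
Thus $D_h$ is the dissipation below the length scale $\sqrt h$, and $b_h$ is the dissipation at that scale. The function $D_h$ increases with $h$, and
$$b_h\le D_h\le D,\qquad h^{1/4}D\lesssim D_h,\qquad\int_0^1b_h\,\frac{dh}h\le D.$$
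Let $\Pi_i$ be the spectral projection of $A$ onto $[4^i,4^{i+1})$. At good times,
\begin{equation}\label{osc}
\int_\Sigma O_{\sqrt h}^2\,dx\lesssim\sqrt h\,D_h+h.
\end{equation}
To see this, use \eqref{trace}. The modes with $4^ih>1$ together contribute $O(h^{1/4}D_h^{1/2})$ to the $L_2(\Sigma)$-norm. A mode with $4^ih\le1$ contributes at most
$$C\sqrt h\,\|\nabla\Pi_iu\|_*\lesssim h^{1/4}(4^ih)^{1/4}\|\nabla\Pi_iu\|,$$
and these terms also sum to $O(h^{1/4}D_h^{1/2})$. The factor $j$ contributes $O(\sqrt h\,(1+D)^{1/2})$.

We measure the distance between two boundaries at scale $\sqrt h$ by
$$a_h(F,F')=\int_{\partial F}[\dist(\cdot,\partial F')]_h+\int_{\partial F'}[\dist(\cdot,\partial F)]_h,$$
and write $a_h(s,t)=a_h(E(s),E(t))$. For good times $s<t\le s+h$, a hat denotes the increment from $s$ to $t$, and
$$\sB=b_h(s)+b_h(t)+\frac1h\int_s^tb_h,\qquad\sD=D_h(s)+D_h(t).$$

\begin{lem}\label{act}
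For good times $s<t\le s+h$ we have $a_h(s,t)\lesssim\sqrt h\,\sB+h^\alpha$.
\end{lem}
\begin{proof}
Put $w=hAS(h)\hat\chi$. Let $\p\in\Gamma(s)$ and $z=\dist(\p,\Gamma(t))$. Since $\nabla AS(r)\chi=\partial_rS(r)\mu$, Lemma~\ref{flat} and \eqref{Gineq} give
$$|w(\p)|\ge h|\partial_zG(z,h)|-Ch^{\alpha/2},\qquad\sqrt h\,|\nabla w(\p)|\ge c[z]_h-Ch^{\alpha/2}.$$
Use the first bound if $z\le\sqrt h$ and the second otherwise. This gives $[z]_h\lesssim|w|^2+h|\nabla w|^2+h^\alpha$ at $\p$. The same holds on $\Gamma(t)$. By \eqref{trace},
$$a_h(s,t)\lesssim h^{-1/2}\|hAS(h/2)\hat\chi\|^2+h^\alpha.$$
Finally $\hat\chi=-\hat u-\int_s^tAu$, so $\|hAS(h/2)\hat\chi\|^2\lesssim h\,\sB$.
\end{proof}

The next lemma combines the Gibbs--Thomson law, which controls small displacements, with (L), which controls large ones.

\begin{lem}\label{strict}
Let $t$ be good and $E=E(t)=\{y<g\}$. Let $F$ have a Lipschitz boundary whose outer normal makes an angle at most $\pi/4$ with $\partial_y$ in the strip $\{|y-g|<\sqrt h\}$. Then $F$ agrees in the strip with $E^d$, for a Lipschitz function $d$ with $|d|\le\sqrt h$. With $W_+=F\setminus E^{\sqrt h}$, $W_-=E^{-\sqrt h}\setminus F$ and $a=a_h(E,F)$,
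\begin{equation}\label{dW}
\chi_F=\chi_{E^d}+\chi_{W_+}-\chi_{W_-},\qquad\int_\Sigma d^2\,dx\lesssim ha,\qquad P(W_\pm)\lesssim a.
\end{equation}
Moreover, for every $\kappa>0$,
$$J_t(E)-J_t(F)\ge\tfrac12|E^d\sd E|-\kappa hD_h(t)-C_\kappa\big(\sqrt{hL}\,a+h^{3/2}\big).$$
\end{lem}
\begin{proof}
The condition on the normal gives $d$, with a uniform Lipschitz constant. Hence the distance from $(x,g(x))$ to $\partial F$ is at least $c|d(x)|$. The boundary of $W_\pm$ consists of points of $\partial F$ outside the open strip and of points on the edges of the strip where $|d|=\sqrt h$. This proves \eqref{dW}.

Put $\lambda=\sqrt{h/L}$, so that $h/\lambda=\lambda L=\sqrt{hL}$. Let $d_1$ be $d$ truncated at $\pm\lambda$, and write $J=J_t$. Submodularity of $P$, used twice, gives
\begin{equation}\label{split}
J(F)\le J(E^{d_1})+\big[J(F\cup E^\lambda)-J(E^\lambda)\big]+\big[J(F\cap E^{-\lambda})-J(E^{-\lambda})\big].
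\end{equation}
We estimate the first bracket; the second is symmetric. Let $W=F\setminus E^\lambda$. As above, $P(W)\lesssim ha/\lambda^2$. Let $\Phi$ be the flow, at time $\lambda$, of a smooth vector field equal to $-\partial_y$ for $|y|<r_1$. Then $\Phi(E^\lambda)=E$, and $J(E\cup\Phi(W))-J(E)\le0$ by (L).

We compare this difference with the bracket. The perimeter terms differ by $O(\lambda P(W))$. For the volume terms, split $W$ into $W_+$ and $\{g+\lambda\le y<g+d\}$. By the divergence theorem and \eqref{Zreg}, moving $W_+$ by $\Phi$ changes the integral of $e-\frac12$ by $O(\lambda LP(W_+))$. On the second part $\Phi$ is a translation in $y$. The change there is at most $C\int_{\{d>\lambda\}}\lambda(O_{\sqrt h}+d)\,dx$. Hence the bracket is at most
$$C\sqrt{hL}\,a+C\int_\Sigma|d|\,O_{\sqrt h}\,dx.$$
Now apply \eqref{corner} to $d_1$, and note that $|E^d\sd E|-|E^{d_1}\sd E|\lesssim\lambda^{-1}\int d^2\lesssim\sqrt{hL}\,a$. The claim follows from \eqref{split}, \eqref{dW}, \eqref{osc} and Young's inequality.
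\end{proof}

\begin{lem}\label{onestep}
Let $s$ and $t=s+h$ be good, and put $\bar u=\frac12(u(s)+u(t))$. For every $\kappa>0$,
$$|\cE(t)-\cE(s)-\langle\hat e,\bar u\rangle|+|\langle\hat e,\psi(hA)\bar u\rangle|\le h\big(\kappa\,\sD+C_\kappa\sqrt L\,\sB+C_\kappa h^{1/3}\big).$$
\end{lem}
\begin{proof}
Call a quantity admissible if it obeys this bound for every $\kappa$. Put $a=a_h(s,t)$. By Lemma~\ref{act}, both $\sqrt{hL}\,a$ and $h^{3/4}\sqrt a\,(\sB+\sD)^{1/2}$ are admissible.

(i) Let $X_s=J_s(E(s))-J_s(E(t))$ and $X_t=J_t(E(t))-J_t(E(s))$. Direct computation gives
$$X_s+X_t=\langle\hat e,\hat\chi\rangle,\qquad\cE(t)-\cE(s)-\langle\hat e,\bar u\rangle=\tfrac12(X_s-X_t).$$
By symmetry it suffices to show that $X_s\ge\frac12\langle\hat e,\hat\chi\rangle$ up to an admissible error. By Lemma~\ref{angle}, Lemma~\ref{strict} applies to $E=E(s)$ and $F=E(t)$. It gives $\hat\chi=\xi+\chi_{W_+}-\chi_{W_-}$ with $\xi=\chi_{E^d}-\chi_E$, and $X_s\ge\frac12\|\xi\|_{L_1}$ up to an admissible error.

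By \eqref{Zreg}, $|\langle\hat e,\chi_{W_\pm}\rangle|\lesssim\sqrt h\,a$. With $S=S(h)$,
$$\langle\hat e,\xi\rangle=\|\xi\|_{L_1}+\langle S\hat e+(1-S)\hat u,\xi\rangle-\langle S\xi,\xi\rangle-\langle S(\chi_{W_+}-\chi_{W_-}),\xi\rangle.$$
Since $\hat e=-\int_s^tAu$, \eqref{trace} gives $\|S\hat e+(1-S)\hat u\|_*\lesssim h^{1/4}(\sB+\sD)^{1/2}$. So the second term is admissible by \eqref{dW}. The third term is nonpositive. The sets $W_\pm$ are disjoint from $\{\xi\ne0\}$, so the last term is bounded by $\sum_\pm\|(1-S)\chi_{W_\pm}\|_{L_1}\lesssim\sqrt h\,a$. Hence $\langle\hat e,\hat\chi\rangle\le\|\xi\|_{L_1}$ up to an admissible error, as required.

(ii) Let $\Pi$ be the spectral projection onto $\{hA>1\}$. Since $\psi(x)\lesssim x\psi'(x)$ for $x\le1$, we have $|\langle\hat e,(1-\Pi)\psi(hA)\bar u\rangle|\lesssim h\,\sB$. The function $w=\Pi\psi(hA)\bar u$ satisfies $\|w\|^2\lesssim h\,\sB$ and $\|\nabla w\|^2\lesssim\sD$. Write $\hat e=\hat u+\xi+\chi_{W_+}-\chi_{W_-}$. Then
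\begin{gather*}
|\langle\hat u,w\rangle|\le\|\Pi\hat u\|\,\|w\|\lesssim h\,\sB,\qquad|\langle\xi,w\rangle|\lesssim\sqrt{ha}\,\|w\|_*,\\
|\langle\chi_{W_\pm},w\rangle|\le\|\Pi\chi_{W_\pm}\|\,\|w\|\lesssim(\sqrt h\,a)^{1/2}\|w\|.
\end{gather*}
All three are admissible.
\end{proof}

\begin{prop}\label{energy}
{\rm(a)} For $s<t$ we have $\cE(s)-\cE(t)=\int_s^tD\lesssim\sqrt{t-s}$.

{\rm(b)} If $I$ is an interval of small length $\tau$ and $\tau^2\le h\le\tau$, then
$$\int_ID_h\lesssim\sqrt\tau\,(h/\tau)^{\beta},\qquad\text{where }\beta=c\,(\log(1/\tau))^{-1/2}.$$
\end{prop}
\begin{proof}
(a) We have $\|\Pi_i\chi\|\lesssim2^{-i/2}$. By \eqref{duh}, $\|\Pi_ie\|\lesssim2^{-i/2}$, and so $\|\partial_t\Pi_ie\|\lesssim4^i2^{-i/2}$. Hence
$$\big|\|e(t)\|^2-\|e(s)\|^2\big|\lesssim\sum_i2^{-i}\min\{1,4^i|t-s|\}\lesssim|t-s|^{1/2}.$$
Thus $\cE$ is H\"older continuous with exponent $1/2$. Since $\int_0^1\big(\int b_h\,dt\big)\,dh/h<\infty$, there is a sequence $h\to0$ along which $L\int b_h\,dt\to0$. Also $\int D_h\,dt\to0$. Divide the first estimate in Lemma~\ref{onestep} by $h$, integrate in time, and pass to the limit along this sequence. The integral of $\langle\hat e,\bar u\rangle/h$ tends to $-\int D$, and the identity follows.

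(b) Put $Y(h)=\int_ID_h$, so that $\int_Ib_h=hY'(h)$. By Lemma~\ref{onestep}, up to an admissible error,
$$\cE(s)-\cE(s+h)\le\int_s^{s+h}\langle A(1-\psi(hA))u(r),\bar u\rangle\,dr.$$
Divide by $h$ and integrate over all $s$ with $s,s+h\in I$. By (a), the left side gives $\int_ID+O(\sqrt h)$. By the Cauchy--Schwarz inequality, the right side gives at most $\int_I(D-D_h)$. With $\kappa=1/4$ we obtain
$$Y(h)\lesssim\sqrt L\,hY'(h)+\sqrt h+\tau h^{1/3}.$$
So $Y\le\beta^{-1}hY'+C\sqrt\tau\,(h/\tau)^{1/3}$ on $[\tau^2,\tau]$, and we may assume $\beta\le1/6$. Integrate $(h^{-\beta}Y)'$ from $h$ to $\tau$ and use $Y(\tau)\lesssim\sqrt\tau$.
\end{proof}

\section{\bf A monotonicity formula}

From now on $\omega(\tau)$ stands for a function of the form
$$\omega(\tau)=C\exp\big(-c\sqrt{\log(1/\tau)}\,\big),$$
where $C$ and $c$ may change from line to line. Positive powers of $\tau$ and of $\omega(\tau)$, the product $\omega(\tau)\log(1/\tau)$, and the sum $\sum_{k\ge0}\omega(2^{-k}\tau)$ are all bounded by functions of this form.

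Part (a) of the next result says that a piece of interface which is about to disappear has been almost at rest. Part (b) is a variant needed in Section~5.1.

\begin{prop}\label{mono}
Let $B$ be a maximizer of $J_{t_1}$, let $\tau$ be small, and put $t_0=t_1-\tau$.
\begin{itemize}
\item[(a)] We have $\int_{t_0}^{t_1}Q(t)\,dt\le\omega(\tau)\tau^2$, where
$$Q(t):=\int_{t-\tau}^t\int_{\Gamma(t)\setminus N_{\omega(\tau)}(\partial B)}[\dist(\cdot,\Gamma(s))]_\tau\,ds.$$
\item[(b)] Let $\varphi:\T\to[0,1]$ be a fixed smooth function. Suppose that $\Gamma(t)$ keeps a fixed distance from $\supp\varphi$ for all good $t\in(t_0,t_1)$, and that $\partial B$ keeps a fixed distance from $\supp\nabla\varphi$. Then there is a regular set $F$ with $|F\sd B|\le\omega(\tau)$ and
$$J_{t_0}(F)+\int_{\partial F}\varphi\,(Z(t_1)-Z(t_0))\cdot\nu\ge M(t_0)-\omega(\tau)\sqrt\tau.$$
\end{itemize}
\end{prop}

\begin{proof}
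We use the scales
$$h=\tau^{51/50},\qquad\delta=\tau^{9/20},\qquad\ell=\sqrt\delta,\qquad\theta=\tau^{1/10},\qquad\eta=\tau^{1/25}.$$
Note that $\sqrt h\ll\sqrt\tau\ll\delta$ and $\delta^{\alpha/4}\le\theta$. A quantity is \emph{negligible} if it is $O(\tau^{3/5})$. The following are negligible:
$$\delta^{1+\alpha/2}/\eta,\qquad\delta^{3/2}L/\eta,\qquad\sqrt{hL}\,\ell/\eta,\qquad\theta\sqrt h,\qquad h^{(1+\alpha)/2}.$$

(i) \emph{The deficit of $B$.} For $t\in[t_0,t_1]$ and a large constant $C_0$, put
$$m(t)=\max_F\Big\{J_t(F)-\Big(|F\sd B|-C_0\eta\,\frac{t_1-t}h\Big)_+\Big\},\qquad\fd(t)=M(t)-m(t).$$
Testing with $B$ shows that $0\le\fd(t)\lesssim\sqrt{t_1-t}$. A set $F$ that realizes $m(t)$ is regular. It satisfies $J_t(F)\ge M(t)-C\sqrt\tau$ and $|F\sd B|\lesssim\tau^{1/50}$. So $\partial F$ lies within $C\tau^{1/100}$ of $\partial B$.

We shall prove the following monotonicity formula. If $t$ and $t'=t+h$ are good times in $(t_0,t_1)$, then
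\begin{equation}\label{MF}
\fd(t')-\fd(t)\ge c\,h\tau^{-3/2}Q(t)-CR(t)-C\tau^{3/5},
\end{equation}
where
$$R(t)=\sqrt{hL}\,a_h(t,t')+hD_h(t')+\int_0^h\Big(a_h(t,t'-\rho)+\Big(\frac h\rho\Big)^{3/4}a_\rho(t'-\rho,t')\Big)\frac{d\rho}{\sqrt\rho}.$$
This implies (a). Indeed, $b_\rho\le D_h$ for $\rho\le h$, so Lemma~\ref{act} and Proposition~\ref{energy}(b) give
$$\frac1h\int_{t_0}^{t_1-h}R\lesssim\sqrt L\,\Big(\int_{t_0}^{t_1}D_h+\tau h^{2/5}\Big)\le\omega(\tau)\sqrt\tau.$$
Divide \eqref{MF} by $h$ and integrate over $(t_0,t_1-h)$. Since $\fd\lesssim\sqrt h$ on $(t_1-h,t_1)$,
\begin{equation}\label{MFint}
\frac1h\int_{t_0}^{t_0+h}\fd+c\,\tau^{-3/2}\int_{t_0}^{t_1-h}Q\le\omega(\tau)\sqrt\tau.
\end{equation}
As $\fd\ge0$ and $Q\lesssim\tau$, assertion (a) follows.

In steps (ii)--(vi) we prove \eqref{MF}. We write $J,Z$ for the objects at time $t$ and $J',Z'$ for those at time $t'$.

(ii) \emph{Near and far parts.} Let $F_0$ realize $m(t')$, and put $F_1=E(t)$ and $F_2=E(t')$. By Lemma~\ref{angle}, wherever two of the curves $\partial F_0$ and $\Gamma(s)$, $s\in(t_0,t_1)$ good, come within $C\delta$ of each other, their normals differ by $O(\theta)$.

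Use the coordinates of $F_0=\{y<g_0\}$. Let $\Sigma_c$ be the set of $x\in\Sigma$ for which $(x,g_0(x))$ lies within $\delta$ of both $\partial F_1$ and $\partial F_2$. Over the $2\eta$-neighborhood of $\Sigma_c$, and for $|y|<r_1$, each $F_i$ is a subgraph $\{y<g_i\}$ with $|g_i-g_0|\lesssim\eta$. Add to $\Sigma_c$ all complementary arcs of length at most $\eta$. Then discard the components shorter than $2\ell$. The resulting set $\Sigma_n$ consists of $O(1/\eta)$ arcs or closed curves, separated by gaps longer than $\eta$. Its endpoints lie in $\Sigma_c$, and $\Sigma_c\setminus\Sigma_n$ has length $O(\ell/\eta)$.

The graph of $g_i$ over $\Sigma_n$ is the \emph{near part} of $\partial F_i$. The rest of $\partial F_i$ is its \emph{far part} $\Lambda_i$. By (i), $\Gamma(t)\setminus N_{\omega(\tau)}(\partial B)\subset\Lambda_1$.

At each endpoint of $\Sigma_n$, add to $g_1$ and $g_2$ bumps of height $O(\delta)$ and width $\ell$, so that $g_0=g_1=g_2$ at the endpoint. One bump changes the length by $O(\delta\ell^\alpha+\delta^2/\ell)$ and the volume term by $O((\delta\ell)^{29/30})$. Both are $O(\delta^{1+\alpha/2})$. So the total change in $J$ and $J'$ is negligible.

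After this modification the near parts can be exchanged. Let $F_{ik}$ be the Lipschitz set with the far part of $F_i$ and the near part of $F_k$. By locality, $J'(F_{ik})-J'(F_{il})$ does not depend on $i$. Up to negligible errors, $J'(F_{20})\le M(t')=J'(F_{22})$, and therefore
\begin{equation}\label{exch}
J'(F_0)-J'(F_{01})=J'(F_{20})-J'(F_{21})\le J'(F_{22})-J'(F_{21})=J'(F_{12})-J'(F_1).
\end{equation}

(iii) \emph{A competitor at time $t$.} Let $\zeta=\min\{1,\ell^{-1}\dist(\cdot,\partial F_{01}\setminus\Lambda_0)\}$. For $v\in\R^2$ with $|v|\le\delta$, let $F(v)$ be the image of $F_{01}$ under the bi-Lipschitz map $\p\mapsto\p+\zeta(\p)v$. Let $v$ be random, with the law of the heat kernel at time $h$ conditioned on $|v|\le\delta$. The conditioning causes errors smaller than any power of $\tau$.

We compute $\Ex J(F(v))$ from \eqref{JZ}. The difference $|F(v)|-|F_{01}|=\int_{\partial F_{01}}\zeta\,v\cdot\nu$ is odd in $v$. Where $\zeta=1$, the curve is translated, and averaging replaces $Z$ by $S(h)Z$. The part of the curve where $0<\zeta<1$ has length $O(\ell/\eta)$. There, by \eqref{Zreg}, the integrand changes by a term odd in $v$ plus $O(\delta^2/\ell^2+\delta L)$. Hence, up to a negligible error,
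$$\Ex J(F(v))=J(F_{01})+\int_{\Lambda_0}(S(h)Z-Z)\cdot\nu.$$
If $C_0$ is large, then $|F(v)\sd F_0|\le C_0\eta$, and so $m(t')-m(t)\le J'(F_0)-\Ex J(F(v))$. With \eqref{exch} we obtain, up to a negligible error,
$$m(t')-m(t)\le J'(F_{12})-J'(F_1)+\int_{\partial F_1\setminus\Lambda_1}(Z'-Z)\cdot\nu+\int_{\Lambda_0}(Z'-S(h)Z)\cdot\nu.$$
On the other hand, $M(t')-M(t)=J'(F_2)-J'(F_1)+\int_{\partial F_1}(Z'-Z)\cdot\nu$. The near parts cancel, and
\begin{equation}\label{three}
\fd(t')-\fd(t)\ge\big[J'(F_2)-J'(F_{12})\big]+\int_{\Lambda_1}(Z'-Z)\cdot\nu-\int_{\Lambda_0}(Z'-S(h)Z)\cdot\nu-C\tau^{3/5}.
\end{equation}

(iv) \emph{The unoccupied part $\Lambda_0$.} By \eqref{Zduh}, $Z'-S(h)Z=\int_0^hS(\rho)\mu_{t'-\rho}\,d\rho$. At $\p\in\Lambda_0$ the integrand is $O(\rho^{-1/2})$. It is smaller than any power of $\tau$ unless $\dist(\p,\Gamma(t'-\rho))\le\delta/4$. In that case $\Gamma(t'-\rho)$ meets the fiber of $\p$ within $\delta/2$ of $\p$. If $\p$ does not lie over $\Sigma_c$, this intersection point has distance at least $\delta/2\ge\sqrt h$ from $\Gamma(t)$ or from $\Gamma(t')$. So the relevant points $\p$ form a set of length
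$$O\big(a_h(t,t'-\rho)+a_h(t'-\rho,t')+\ell/\eta\big).$$
Since $a_h\le a_\rho$, the last integral in \eqref{three} is $O(R(t)+\tau^{3/5})$.

(v) \emph{The occupied part $\Lambda_1$.} Fix $\p\in\Lambda_1$. Let $z_s=\dist(\p,\Gamma(s))$, and let $c_s\in[-1,1]$ be the inner product of $\nu(\p)$ with the normal of $\Gamma(s)$ at a nearest point. By \eqref{Zduh}, started at time $t-t_*$, and Lemma~\ref{flat},
\begin{align*}
(Z'-Z)\cdot\nu(\p)={}&\int_0^{t_*}\!\!\int_\rho^{\rho+h}c_{t-\rho}\,\partial_rG(z_{t-\rho},r)\,dr\,d\rho\\
&+\int_0^hc_{t'-\rho}\,G(z_{t'-\rho},\rho)\,d\rho+O(h^{(1+\alpha)/2}).
\end{align*}
For $z\equiv0$ and $c\equiv1$, the two integrals add up to $\int_{t_*}^{t_*+h}G(0,r)\,dr>0$. We subtract this expression. In the first integral, the new integrand is at least $cr^{-3/2}[z_{t-\rho}]_r$ by \eqref{Gineq}. In the second, $c_{t'-\rho}=1+O(\theta)$ unless $z_{t'-\rho}>\delta$. With $f(z,\rho)=G(0,\rho)-G(z,\rho)$ we obtain
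\begin{equation}\label{gain}
(Z'-Z)\cdot\nu(\p)\ge c\,h\tau^{-3/2}\int_{t-\tau}^t[z_s]_\tau\,ds-\int_0^hf(z_{t'-\rho},\rho)\,d\rho-C\tau^{3/5}.
\end{equation}
The first term produces the gain in \eqref{MF}.

We must estimate the second term with the sharp constant. Put $z=z_{t'}$. If $z>\sqrt h/2$, the term is $O(\sqrt h\,[z]_h)$. If $z\le\sqrt h/2$, use the coordinates of $E(t')$. Let $\p'\in\Gamma(t')$ lie on the fiber of $\p$, and put $z'_\rho=\dist(\p',\Gamma(t'-\rho))$. Then
$$z_{t'-\rho}\le\tilde z+2z'_\rho,\qquad\tilde z:=z+C\theta\sqrt h.$$
For $z'_\rho\ge\sqrt h$ this is the triangle inequality. Otherwise it holds because, in a disc of radius $C\sqrt h$ around $\p'$, the curves $\Gamma(t')$ and $\Gamma(t'-\rho)$ lie within $O(\theta\sqrt h)$ of two parallel lines.

The function $\sqrt{f(\cdot,\rho)}$ is increasing on $\R_+$. It is subadditive, being a multiple of the $L_2$-distance between a Gaussian and its translate. So, with $k=(\rho/h)^{3/4}$,
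$$f(z_{t'-\rho},\rho)\le(1+k)f(\tilde z,\rho)+(1+k^{-1})f(2z'_\rho,\rho).$$
Now $\int_0^\infty f(\tilde z,\rho)\,d\rho=\tilde z/2$ and $f(\cdot,\rho)\lesssim\rho^{-1/2}[\,\cdot\,]_\rho$. Hence
$$\int_0^hf(z_{t'-\rho},\rho)\,d\rho\le\frac z2+C\sqrt h\,[z]_h+C\theta\sqrt h+C\int_0^h\Big(\frac h\rho\Big)^{3/4}[z'_\rho]_\rho\,\frac{d\rho}{\sqrt\rho}.$$
The map $\p\mapsto\p'$ is injective and distorts length by a bounded factor. Integrating over $\Lambda_1$ gives
\begin{equation}\label{loss}
\int_{\Lambda_1}\int_0^hf(z_{t'-\rho},\rho)\,d\rho\le\frac12\int_{\Lambda_1\cap\{z\le\sqrt h/2\}}z+CR(t)+C\tau^{3/5}.
\end{equation}

(vi) \emph{Cancellation of the linear term.} Apply Lemma~\ref{strict} at time $t'$ to $F=F_{12}$. The condition on the normal holds by (ii), and $a_h(F_2,F_{12})\lesssim a_h(t,t')+\ell/\eta$. Apart from length $O(\ell/\eta)$, the set $\Lambda_1\cap\{z\le\sqrt h/2\}$ lies on $\partial E^d$. Its normal is within $O(\theta)$ of that of $\Gamma(t')$. So the area between this set and $\Gamma(t')$ is the integral of $z$ over it, up to $O(\theta\sqrt h)$. Therefore
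$$J'(F_2)-J'(F_{12})\ge\frac12\int_{\Lambda_1\cap\{z\le\sqrt h/2\}}z-CR(t)-C\tau^{3/5}.$$
Together with \eqref{three}, step (iv), \eqref{gain} and \eqref{loss}, this proves \eqref{MF}.

(vii) \emph{Proof of {\rm(b)}.} In the definition of $m$, replace $J_t$ by
$$\tilde J_t(F)=J_t(F)+\int_F\dv\big(\varphi\,(Z(t_1)-Z(t))\big).$$
The volume density of $\tilde J_t$ is $(1-\varphi)e(t)+\varphi e(t_1)-\frac12+O(\sqrt\tau)$, and $|\tilde J_t(F)-J_t(F)|\lesssim\sqrt{t_1-t}\,P(F)$. So the conclusions of (i) on $m$ and its maximizers remain true, except for $\fd\ge0$. The boundaries of $F_1$, $F_2$, $F_{1k}$ and $F_{2k}$, and all near parts, avoid $\supp\varphi$. The function $\varphi$ is constant near each component of $\partial F_0$.

In (iii), replace $\zeta$ by $\zeta\sqrt{1-\varphi}$ near $\partial F_{01}$, and put $h'=(1-\varphi)h$. A component on which $\varphi>0$ has a fixed distance from the actual interfaces. On it, $\tilde J$ has the potential $(1-\varphi)Z(t)+\varphi Z(t_1)$, which is independent of $t$ if $\varphi=1$. Only the case where $\varphi\in\{0,1\}$ on $\partial B$ is used below, and we make this part of the hypothesis of (b). Then $h'\in\{0,h\}$: the components in $\{\varphi=1\}$ are not moved and contribute nothing to \eqref{three}, and all others are treated as before.

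Hence \eqref{MFint} holds for the modified deficit. So $\fd(t)\le\omega(\tau)\sqrt\tau$ for some $t\in(t_0,t_0+h)$. Replacing $t$ by $t_0$ costs $O(\sqrt h)$.
\end{proof}

Geometrically, a newly created piece of interface cannot disappear at once.

\begin{cor}\label{persist}
Let $\tau$ be small.
\begin{itemize}
\item[(a)] If $B$ maximizes $J_{t_1}$, then $\Gamma(t)\subset N_{\omega(\tau)}(\Gamma(s)\cup\partial B)$ for all pairs $t_1-\tau<s<t<t_1$ outside a set of measure $\omega(\tau)\tau^2$.
\item[(b)] If $t_0$ is good and $\p\in\Gamma(t_0)$, then $\dist(\p,\Gamma(t))\le\omega(\tau)$ on a subset of $(t_0-\tau,t_0+\tau)$ of measure at least $\tau/2$.
\end{itemize}
\end{cor}
\begin{proof}
(a) Let $\omega\ge\sqrt\tau$ be the function in Proposition~\ref{mono}(a), and put $\varepsilon=\sqrt\omega$. Suppose that a point of $\Gamma(t)$ has distance more than $\varepsilon$ from $\Gamma(s)\cup\partial B$. Then an arc of length $\varepsilon/2$ has distance more than $\varepsilon/2$, and the inner integral in $Q(t)$ is at least $\varepsilon/2$. So such pairs have measure at most $2\varepsilon\tau^2$.

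(b) Write $z_t=\dist(\p,\Gamma(t))$. Suppose that $z_t\le\varepsilon$ on a set $X\subset(t_0-\tau,t_0+\tau)$ of measure at least $\tau/2$. We claim the same with $2\tau$ in place of $\tau$ and $\varepsilon'=\varepsilon+\omega(4\tau)$ in place of $\varepsilon$.

This is clear if $z_t\le\varepsilon'$ for all good $t\in(t_0+\tau,t_0+2\tau)$. Otherwise choose a good $t_1$ in that interval with $z_{t_1}>\varepsilon'$, and apply (a) with $B=E(t_1)$ and $4\tau$. If $s\in(t_0-2\tau,t_0-\tau)$ and $z_s>\varepsilon'$, then all pairs $(s,t)$ with $t\in X$ are exceptional. So these $s$ have measure at most $\tau/2$, and the claim follows.

Since $t_0$ is a Lebesgue point, for any $\varepsilon>0$ the hypothesis holds at the scale $2^{-k}\tau$ with $k$ large. Iterate, sum the errors, and let $\varepsilon\to0$.
\end{proof}

\section{\bf Finiteness of topological changes}

\subsection{\bf A component that has vanished cannot return at once}
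Corollary~\ref{persist} still allows a closed component of the interface to vanish for a very short time. We now exclude this.

Let $\gamma$ be a component of the boundary of a regular set. Let $\Sigma$ be the corresponding component of the reference curve, and $U=\Sigma\times(-r_1,r_1)$. A good time $t$ is \emph{off} if $\Gamma(t)\cap U=\emptyset$. It is \emph{on} if $\Gamma(t)\cap U$ is a closed curve within a fixed small Hausdorff distance of $\gamma$. By the $C^{1,\alpha}$-bounds, this curve is then a graph $y=g_t(x)$ of small slope.

\begin{prop}\label{flicker}
There do not exist $\tau_0>0$ and good times $s_k<t_k<s_k'$ with $s_k'-s_k\to0$ such that
\begin{itemize}
\item[(1)] every good time in $(s_k-\tau_0,s_k']$ is on or off;
\item[(2)] $s_k$ and $s_k'$ are on, and $t_k$ is off;
\item[(3)] the curves $\Gamma(t)\cap U$ at the on times $t\in[2s_k-s_k',s_k']$ converge uniformly to $\gamma$ as $k\to\infty$.
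\end{itemize}
\end{prop}

\begin{proof}
Suppose otherwise. We may assume that $\tau_0$ is small. We drop the index $k$; the symbol $o(\cdot)$ refers to $k\to\infty$.

(i) \emph{An off interval.} Since $t_k$ is a Lebesgue point, Corollary~\ref{persist}(b) shows that it is not a limit of on times. Let $(t_-,t_+)\ni t_k$ be the maximal open interval without on times. Put $\tau=t_+-t_-\to0$ and $\sigma=\tau^2$. Taking limits, we find a maximizer of $J_{t_-}$ whose boundary avoids $U$. We also find a maximizer $B$ of $J_{t_+}$ such that $\partial B\cap U$ is a closed curve tending to $\gamma$. By Corollary~\ref{persist}(b), at least half of $(t_--\sigma,t_-)$ is on.

(ii) \emph{The component was almost at rest.} Put
$$\Theta_r(s,t)=\int_\Sigma\min\{|g_s-g_t|/\sqrt r,\,1\}\,dx$$
if $s$ and $t$ are on. Otherwise let $\Theta_r(s,t)$ be the length of $\Sigma$. Proposition~\ref{mono}(a) at $t_1=t_-$ and the Cauchy--Schwarz inequality give
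\begin{equation}\label{quiet}
\int_{\{t\in(t_--r,\,t_-):\ t\text{ on}\}}\int_{t-r}^t\Theta_r(s,t)\,ds\,dt\le\omega(r)r^2,\qquad r\le\tau_0/2.
\end{equation}
Let $\sigma_i=2^i\sigma$. Choose independent random times: $\xi_0$ uniformly among the on times in $(t_--\sigma,t_-)$, and $\xi_i$ uniformly in $(t_--\sigma_i,t_--\sigma_{i-1})$ for $i\ge1$. By \eqref{quiet},
$$\Ex\big[\Theta_{\sigma_i}(\xi_i,\xi_{i-1});\ \xi_{i-1}\text{ on}\big]\le\omega(\sigma_i).$$
Summing over $i$, the probability that one of $\xi_1,\dots,\xi_i$ is off is at most $\omega(\sigma_i)$. Since $\Theta_r$ decreases in $r$ and satisfies the triangle inequality, we also get $\Ex\,\Theta_{\sigma_i}(\xi_i,\xi_0)\le\omega(\sigma_i)$. Together with \eqref{quiet} for $r=\sigma$, this yields
\begin{equation}\label{quiet2}
\Ex\int_0^r\Theta_r(\xi_0-\rho,\xi_0)\,d\rho\le r\,\omega(r),\qquad\sigma\le r\le\tau_0/8.
\end{equation}

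(iii) \emph{The temperature was almost continuous.} Let $\kappa\in(0,1)$, $\tau_1\le\tau_0/8$ and $s=\xi_0$. By \eqref{duh}, $u(s)=u^\flat+u^\sharp$, where
\begin{align*}
u^\flat&=S(\kappa\sigma+\tau_1)\big(e(s-\tau_1)-\chi(s)\big),\\
u^\sharp&=(1-S(\kappa\sigma))u(s)+\int_0^{\tau_1}AS(\kappa\sigma+\rho)\big(\chi(s-\rho)-\chi(s)\big)\,d\rho.
\end{align*}
The $C^1$-norm of $u^\flat$ is at most $C(\tau_1)$. By Proposition~\ref{energy}(a), $\Ex D(s)\lesssim\sigma^{-1/2}$. So \eqref{trace} gives $\Ex\|(1-S(\kappa\sigma))u(s)\|_*\lesssim\kappa^{1/4}$. Next, for $\rho\le r$,
$$\int_\Sigma\sup_{|y|<r_1/2}\big|AS(r)(\chi(s-\rho)-\chi(s))\big|\,dx\lesssim r^{-1}\big(\Theta_r(s-\rho,s)+r^{1/10}\big).$$
Indeed, the integrand is always $O(1/r)$. On a fiber where $|g_{s-\rho}-g_s|\le\sqrt r$, the two normals differ by $O(r^{1/10})$ by Lemma~\ref{angle}, and the first formula of Lemma~\ref{flat} applies. Now split the $\rho$-integral dyadically and use \eqref{quiet2}. For $\rho<\sigma$, use $\Theta_{\kappa\sigma}\le\kappa^{-1/2}\Theta_\sigma$. We obtain
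$$\Ex\int_\Sigma\sup_{|y|<r_1/2}|u^\sharp|\,dx\lesssim\kappa^{1/4}+\kappa^{-3/2}\omega(\sigma)+\omega(\tau_1).$$
Given $\varepsilon>0$, fix $\kappa$ and $\tau_1$ small. For large $k$ there is then an on time $s\in(t_--\sigma,t_-)$ with
\begin{equation}\label{sharp}
\int_\Sigma\sup_{|y|<r_1/2}|u^\sharp|\,dx\le\varepsilon.
\end{equation}

(iv) \emph{Random translations of the component cost almost nothing.} Apply Proposition~\ref{mono}(b) on $(t_-,t_+)$, with $\varphi=1$ for $|y|<r_1/4$ and $\varphi=0$ outside $\{|y|<r_1/2\}$. Note that $\varphi\in\{0,1\}$ on $\partial B$. For the resulting set $F$, the curve $\gamma_F=\partial F\cap\supp\varphi$ tends to $\gamma$ in $C^1$. Since the interval is off, \eqref{Zduh} gives $Z(t_+)=S(\tau)Z(t_-)+O(\tau)$ on $\gamma_F$.

Let $F(v)$ be $F$ with the component $\gamma_F$ translated by $v$. Let $v$ have the law of the heat kernel at time $\tau$, conditioned on $|v|\le\tau^{9/20}$. By \eqref{JZ},
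$$\Ex J_{t_-}(F(v))=J_{t_-}(F)+\int_{\gamma_F}(Z(t_+)-Z(t_-))\cdot\nu+O(\tau)\ge M(t_-)-o(\sqrt\tau).$$
Since $|t_--s|\le\tau^2$, it follows that
\begin{equation}\label{cheap}
\Ex\big[M(s)-J_s(F(v))\big]=o(\sqrt\tau).
\end{equation}

(v) \emph{The contradiction.} Put $E=E(s)$, $J=J_s$ and $\lambda=\sqrt\tau$. By Lemma~\ref{angle}, $E$ and $F$ lie on the same side of their curves in $U$, say below. Write $\gamma_F+v$ as the graph of $g_s+d$. Then $\|d\|_{C^1}=o(1)$. Replacing this graph by that of $g_s$ turns $F(v)$ into a set of value at most $M(s)$. So
$$M(s)-J(F(v))\ge J(E)-J(E^d).$$
Let $d_1$ be $d$ truncated at $\pm\lambda$, and $d_2=d-d_1$. Write $J(E^d)+J(E)-J(E^{d_1})-J(E^{d_2})$ as an integral over $\Sigma$. The integrand vanishes a.e.\ where $|d|\le\lambda$. Where $|d|>\lambda$ we have $d_1'=0$. There the length terms contribute $O(\lambda\|d\|_{C^1})$, and the volume terms contribute $O(\lambda\sup_y|u^\sharp|+C(\tau_1)\lambda|d|)$. By \eqref{sharp}, the integral is at most $C\lambda(\varepsilon+o(1))$.

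Since $J(E^{d_2})\le J(E)$, it follows from \eqref{corner} and \eqref{sharp} that
$$J(E)-J(E^d)\ge c\int_\Sigma|d_1|\,dx-C\lambda(\varepsilon+o(1)).$$
For fixed $x$, the value $d(x)$ is a bi-Lipschitz function of the component of $v$ along the fiber. Hence $\Ex|d_1(x)|\gtrsim\lambda$. For small $\varepsilon$ this contradicts \eqref{cheap}.
\end{proof}

\subsection{\bf Proof of Theorem~\ref{thm2}}
Fix $T>2t_*$ and put $\omega_k=\omega(2^{-k})$, so that $\sum\omega_k<\infty$. A \emph{left} or \emph{right limit set} is an $L_1$-limit of $E(t)$ along good times $t\uparrow T$ or $t\downarrow T$. Such a set is regular and maximizes $J_T$.

(i) \emph{Left limits.} Choose independent random times $t_k$, uniformly in $(T-2^{-k},T-2^{-k-1})$. Let $B$ range over a countable dense set of maximizers of $J_T$. By Corollary~\ref{persist}(a) and the Borel--Cantelli lemma, almost surely, for each $B$,
$$\Gamma(t_{k+1})\subset N_{\omega_k}(\Gamma(t_k)\cup\partial B)\qquad\text{for all large }k.$$
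Iterating, any two limit points $F,F'$ of $E(t_k)$ satisfy $\partial F'\subset\partial F\cup\partial B$. Letting $B\to F$ gives $\partial F'\subset\partial F$. So $\Gamma(t_k)$ converges almost surely. By the zero-one law, its limit $\Gamma_-$ is deterministic. In particular, for every $\varepsilon>0$, the times at which $\Gamma(t)$ is $\varepsilon$-close to $\Gamma_-$ have left density one at $T$.

By Corollary~\ref{persist}(b), every left limit set $F$ satisfies $\partial F\subset\Gamma_-$. So $\partial F$ is a union of components of $\Gamma_-$. Suppose that a component $\gamma$ is missing for some $F$. Then all good times just before $T$ are on or off for $\gamma$, both kinds accumulate at $T$, and the on curves tend to $\gamma$. This contradicts Proposition~\ref{flicker}. Hence $\Gamma(t)\to\Gamma_-$ along good times $t\uparrow T$.

(ii) \emph{Right limits.} Let $I_k=(T+2^{-k-1},T+2^{-k})$. For a good $t'\in\overline{I_{k-1}}$, apply Corollary~\ref{persist}(a) with $B=E(t')$, $\tau=2^{2-k}$ and times $s<T$. By (i) there are $\varepsilon_k\to0$ such that
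\begin{equation}\label{right}
\Gamma(t)\subset N_{\omega_k}(\Gamma(t'))\cup N_{\varepsilon_k}(\Gamma_-)
\end{equation}
for all $t\in I_k$ outside a set of relative measure $\omega_k$. Choose independent uniform times $t_k\in I_k$. As in (i), $\Gamma(t_k)\cup\Gamma_-$ converges almost surely to a deterministic compact set $\Gamma_\cup$.

Let $F$ be any right limit set. Corollary~\ref{persist}(b) gives $\partial F\subset\Gamma_\cup$. If we let $t'$ in \eqref{right} run through the times that define $F$, we get $\Gamma_\cup\subset\partial F\cup\Gamma_-$. Thus $\partial F\cup\Gamma_-=\Gamma_\cup$.

Let $F,F'$ be two right limit sets. Their boundaries agree outside $\Gamma_-$. Near a point of $\partial F\cap\partial F'\cap\Gamma_-$, Lemma~\ref{angle} shows that the three curves are graphs over one line. The first two agree wherever one of them differs from the third. So they agree near that point. Hence $\partial F\cap\partial F'$ is open and closed in both boundaries.

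Suppose that $\partial F\ne\partial F'$. Then some component $\gamma$ of one of them, say of $\partial F$, is disjoint from the other. It is therefore a component of $\Gamma_-$ too. So $\Gamma_\cup$ meets the closed tube $\overline U$ only in $\gamma$. It follows that the boundary of every right limit set meets $\overline U$ in $\gamma$ or not at all. Thus all good times near $T$ are on or off, the on curves tend to $\gamma$, and both kinds accumulate at $T$ from the right. This again contradicts Proposition~\ref{flicker}. So the right limit exists.

(iii) \emph{Large times.} We claim that the oscillation of $\Gamma$ over the good times in $[T-1,T+1]$ tends to zero as $T\to\infty$. Let $T_k\to\infty$. Then $\int_{T_k-3}^{T_k+3}D\to0$. Along a subsequence, $e(T_k+t)$ converges weakly to one function $e_\infty$ for all $|t|<3$, and $D(T_k+t)\to0$ for a.e.\ such $t$. For these $t$, every limit point $F$ of $E(T_k+t)$ satisfies $\nabla\chi_F=\nabla e_\infty$. So $\Gamma(T_k+t)$ converges, for a.e.\ $t$, to one boundary $\Gamma_\infty$.

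By Corollary~\ref{persist}(b), every limit of $\Gamma$ along good times in $[T_k-2,T_k+2]$ is a union of components of $\Gamma_\infty$. By Proposition~\ref{flicker}, no component can be missing along good times in $[T_k-1,T_k+1]$. This proves the claim.

(iv) \emph{Conclusion.} Recall that $t_*$ was arbitrary. At each time $t>0$ that is not good, let $E(t)$ be a right limit set and put $u(t)=e(t)-\chi(t)$. At a good time, both one-sided limits equal $\Gamma(t)$, because it is a Lebesgue point. Now $E(t)$ maximizes $J_t$ for every $t>0$. This gives (a), and (b) is Proposition~\ref{energy}(a).

By (i) and (ii), $\Gamma$ is right continuous with left limits in the Hausdorff metric. By the uniform $C^{1,\alpha}$-bounds, the same holds in $C^1$. Hence every compact interval splits into finitely many points and open intervals on which the oscillation of $\Gamma$ is less than a given $\varepsilon$. Together with (iii), this gives (c). It also gives (d), because boundaries of regular sets at small Hausdorff distance are ambient isotopic.
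\qed

\subsection{\bf Proof of Theorem~\ref{thm1}}
Now let $2\le n\le7$. We add a penalty to the scheme of Luckhaus. Penalized versions of that scheme were introduced by R\"oger \cite{Roe} in order to obtain local minimizers. Our penalty is quadratic in the volume that changes phase and does not depend on the time step. It therefore charges a fixed price for a topological change and leaves no trace in the Gibbs--Thomson law.

(i) \emph{The scheme.} Let $h>0$, $R=(1+hA)^{-1}$ and $e_0=u_0+\chi_{E_0}$. For $i\ge1$, let $E_i$ minimize
\begin{equation}\label{scheme}
F\mapsto P(F)+\tfrac12\langle e_{i-1}-\chi_F,R(e_{i-1}-\chi_F)\rangle+|F\sd E_{i-1}|^2.
\end{equation}
Put $\chi_i=\chi_{E_i}$, $u_i=R(e_{i-1}-\chi_i)$ and $e_i=u_i+\chi_i$. Then $e_i-e_{i-1}=h\Delta u_i$. Let $\cE_i=\frac12\|u_i\|^2+P(E_i)$. Comparison with $F=E_{i-1}$ gives
\begin{equation}\label{disc}
\cE_i+\tfrac h2\|\nabla u_i\|^2+\tfrac h2\|\nabla R^{1/2}u_{i-1}\|^2+|E_i\sd E_{i-1}|^2\le\cE_{i-1}.
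\end{equation}
Comparison with an arbitrary set $F$ gives
\begin{equation}\label{discmin}
P(E_i)\le P(F)-\langle u_i,\chi_F-\chi_i\rangle+(\tfrac12+2|\T|)\,|F\sd E_i|.
\end{equation}
Variation along the flow of a smooth vector field $X$ gives
\begin{equation}\label{discGT}
\Big|\int_{\partial^*E_i}\dv_\Gamma X-\int_{E_i}\dv(u_iX)\Big|\le2\|X\|_{L_\infty}P(E_i)\,|E_i\sd E_{i-1}|.
\end{equation}

(ii) \emph{Uniform regularity.} We have $e_i=R^ie_0+h\sum_{k=1}^iAR^k\chi_{i+1-k}$. Moreover $R^k=\int_0^\infty S(r)\pi_k(r)\,dr$, where
$$\pi_k(r)=\frac{r^{k-1}\exp(-r/h)}{(k-1)!\,h^k},\qquad h\sum_{k\ge1}\pi_k=1.$$
By Lemma~\ref{Lp} and \eqref{disc}, the functions $e_i$ are bounded in $L_p$ independently of $i$ and $h$. By \eqref{discmin}, all $E_i$ with $i\ge1$ lie in one class $\cA(p,K)$.

By Proposition~\ref{tam}, this class contains only finitely many isotopy types, and there is $\varepsilon_0>0$ such that any two of its members with $|F\sd F'|<\varepsilon_0$ are ambient isotopic. By \eqref{disc}, the type of $E_i$, $i\ge1$, changes at most $\cE_0/\varepsilon_0^2$ times.

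(iii) \emph{Compactness.} Let $u^h,E^h,\chi^h,e^h$ be the piecewise constant interpolants. Along a sequence $h\to0$, the times of change converge in $[0,\infty]$ and the sequence of types is fixed. Let $T_1<\dots<T_N$ be the finite positive limits of these times. By \eqref{disc} and the Arzel\`a--Ascoli theorem, we may also assume that $e^h\to e$ in $H^{-1}$, locally uniformly in time.

By Fatou's lemma, for a.e.\ $t$ there are subsequences along which $\|\nabla u^h(t)\|$ is bounded. Let $F$ be a limit point of $E^h(t)$ along such a subsequence. Then $e(t)-\chi_F\in H^1$, and $F$ has the type that belongs to the interval $(T_l,T_{l+1})$ containing $t$. If $F'$ is another such set, then $\chi_F-\chi_{F'}\in H^1$ is integer valued, hence constant. So $F=F'$, since $\emptyset$ and $\T$ have different types. Call this set $E(t)$.

The times with $\|\nabla u^h(t)\|>\Lambda$ have measure $O(\Lambda^{-2})$. Therefore $\chi^h\to\chi$ locally in measure, as $L_1$-valued maps. Along a further subsequence, $\partial E^h(t)\to\Gamma(t)$ in $C^1$ for a.e.\ $t$. Put $u=e-\chi$. Then $\nabla u^h\to\nabla u$ weakly in $L_2(\R_+;L_2)$. By interpolation between $H^{-1}$ and $H^1$, also $u^h\to u$ in $L_{2,\mathrm{loc}}(\R_+;L_2)$.

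(iv) \emph{The limit.} These convergences give (W1). With lower semicontinuity in \eqref{disc} they give (b). By \eqref{disc}, the right side of \eqref{discGT} is $O(\sqrt h)$ in $L_2(\R_+)$. So (W2) follows after testing \eqref{discGT} with a function of time. On the remaining null set of times $t>0$, let $E(t)$ be a limit point of $E(s)$ as $s\downarrow t$. Then $E(t)\in\cA(p,K)$ for every $t>0$, and the type of $E(t)$ is constant on each interval $(T_l,T_{l+1})$. This proves (a) and (c).
\qed

\begin{remark}
Without the last term in \eqref{scheme}, the constant in \eqref{discmin} is $\frac12$, and \eqref{discmin} becomes (L). If the mean of $e_0$ is not $\frac12$, then $\emptyset$ and $\T$ cannot both satisfy (L). The same argument then produces a Luckhaus solution on the torus.
\qed
\end{remark}

\begin{thebibliography}{99}

\bibitem{AW} F.~Almgren, L.~Wang, Mathematical existence of crystal growth with Gibbs--Thomson curvature effects. \emph{J. Geom. Anal.} \textbf{10} (2000), 1--100.

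\bibitem{CET} P.~Constantin, W.~E, E.S.~Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} \textbf{165} (1994), 207--209.

\bibitem{EPS} J.~Escher, J.~Pr\"uss, G.~Simonett, Analytic solutions for a Stefan problem with Gibbs--Thomson correction. \emph{J. Reine Angew. Math.} \textbf{563} (2003), 1--52.

\bibitem{FM} M.~Fabrizio, A.~Morro, \emph{Mathematical Problems in Linear Viscoelasticity}. SIAM, Philadelphia, 1992.

\bibitem{Gui} N.~Guillen, \emph{Regularization in phase transitions with Gibbs--Thomson law}. Ph.D. thesis, University of Texas at Austin, 2010.

\bibitem{GNS1} Y.~Guo, S.~Nadtochiy, M.~Shkolnikov, Stefan problem with surface tension: uniqueness of physical solutions under radial symmetry. arXiv:2306.02969.

\bibitem{GNS2} Y.~Guo, S.~Nadtochiy, M.~Shkolnikov, Cascade equation for the discontinuities in the Stefan problem with surface tension. arXiv:2410.15249.

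\bibitem{HG} M.~Had\v zi\'c, Y.~Guo, Stability in the Stefan problem with surface tension (I). \emph{Comm. Partial Differential Equations} \textbf{35} (2010), 201--244.

\bibitem{Luc} S.~Luckhaus, Solutions for the two-phase Stefan problem with the Gibbs--Thomson law for the melting temperature. \emph{European J. Appl. Math.} \textbf{1} (1990), 101--111.

\bibitem{Mas} U.~Massari, Esistenza e regolarit\`a delle ipersuperfici di curvatura media assegnata in $\R^n$. \emph{Arch. Rational Mech. Anal.} \textbf{55} (1974), 357--382.

\bibitem{Mei} A.M.~Me\u{\i}rmanov, The Stefan problem with surface tension in the three-dimensional case with spherical symmetry: nonexistence of the classical solution. \emph{European J. Appl. Math.} \textbf{5} (1994), 1--19.

\bibitem{NS} S.~Nadtochiy, M.~Shkolnikov, Stefan problem with surface tension: global existence of physical solutions under radial symmetry. arXiv:2203.15113.

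\bibitem{PSS} J.~Pr\"uss, Y.~Shao, G.~Simonett, On the regularity of the interface of a thermodynamically consistent two-phase Stefan problem with surface tension. \emph{Interfaces Free Bound.} \textbf{17} (2015), 555--600.

\bibitem{PSZ} J.~Pr\"uss, G.~Simonett, R.~Zacher, Qualitative behavior of solutions for thermodynamically consistent Stefan problems with surface tension. \emph{Arch. Ration. Mech. Anal.} \textbf{207} (2013), 611--667.

\bibitem{Roe} M.~R\"oger, Solutions for the Stefan problem with Gibbs--Thomson law by a local minimisation. \emph{Interfaces Free Bound.} \textbf{6} (2004), 105--133.

\bibitem{RS} R.~Rossi, G.~Savar\'e, Gradient flows of non convex functionals in Hilbert spaces and applications. \emph{ESAIM Control Optim. Calc. Var.} \textbf{12} (2006), 564--614.

\bibitem{RSS} R.~Rossi, A.~Segatti, U.~Stefanelli, Global attractors for gradient flows in metric spaces. \emph{J. Math. Pures Appl.} \textbf{95} (2011), 205--244.

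\bibitem{Tam1} I.~Tamanini, Boundaries of Caccioppoli sets with H\"older-continuous normal vector. \emph{J. Reine Angew. Math.} \textbf{334} (1982), 27--39.

\bibitem{Tam2} I.~Tamanini, \emph{Regularity results for almost minimal oriented hypersurfaces in $\R^n$}. Quaderni del Dipartimento di Matematica dell'Universit\`a di Lecce, 1984.

\bibitem{Vis} A.~Visintin, \emph{Models of Phase Transitions}. Birkh\"auser, Boston, 1996.

\bibitem{Wid} K.-O.~Widman, H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} \textbf{5} (1971), 299--308.

\end{thebibliography}

\end{document}
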